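# CaTherine wheels for Liouville quantum gravity: the critical case, all roots, sharp regularity and metric gluing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari and Gwynne constructed the space-filling contour curve of the γ-LQG geodesic tree rooted at ∞, for γ<2. We construct it for all γ∈(0,2], simultaneously for every root at which it can exist. We prove that the LQG metric is the metric gluing of its geodesic tree, which extends the formula defining the Brownian map to all γ∈(0,2]. For γ<2 we find the optimal Hölder exponent of the curve and prove a uniform dimension formula. The main tool is a pattern theorem valid for all geodesics at once.

## 1. Introduction

Let $h$ be a whole-plane Gaussian free field with mean zero on the unit circle. Let $\gamma\in(0,2]$, and let $D=D_h$ be the γ-LQG metric. Geodesics are length-minimizing and have unit speed. Points of $\mathbb Q^2$ are called *rational*.

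A *CaTherine wheel* is a continuous surjection $f:S^1\to\hat{\mathbb C}$ such that, for each closed interval $J$, the set $f(J)$ is a closed topological disc and $f(\partial J)\subset\partial f(J)$. It determines two disjoint dense trees $Z^\pm$ and is the contour exploration of each [CL]. Uniqueness of wheels is meant up to reparametrization.

For $\rho\in\hat{\mathbb C}$, a *ρ-geodesic* is a geodesic from a point of $\mathbb C$ to $\rho$, which is a ray if $\rho=\infty$. A *ρ-segment* is a compact segment of a ρ-geodesic, traversed in either direction. Let $Z_\rho$ be the set of interior points of ρ-geodesics. We add $\rho$ to this set if $\rho\in\mathbb C$ and two nonconstant ρ-geodesics meet only at $\rho$.

### Previous results

Calegari and Gwynne [CG] characterize the trees that arise from wheels. Their main LQG theorem says that **for γ<2 there is a unique wheel with $Z^+=Z_\infty$**. Parametrizing it by the LQG area $\mu$ gives a curve $g:\mathbb R\to\mathbb C$ with $\mu(g[s,t])=t-s$ [CG, Theorems 1.7 and 1.8]. They leave γ=2 open and give no modulus of continuity.

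Confluence of geodesics from a fixed point is known for all γ≤2 [GM1, DG1], with refinements for γ<2 in [GPS]. Bhatia and Kavvadias [BK] prove strong confluence of arbitrary geodesics for γ<2, and conjecture a sharp quantitative form [BK, Remark 3].

More is known for the Brownian map, which corresponds to $\gamma=\sqrt{8/3}$ [MS]. Its contour curve is Hölder of every order below $1/4$, and sharp strong confluence holds [MQ2]. Its metric is a gluing of its geodesic tree. This identity, "$D=D^*$", is the key step in the uniqueness theorems of Le Gall [LG] and Miermont [Mi].

### New results

Call $\rho$ *regular* if every rational point has exactly one ρ-geodesic. Each fixed point of $\mathbb C$ is almost surely regular.

**Theorem A (existence).** Let $\gamma\in(0,2]$. Almost surely, for every $\rho\in\hat{\mathbb C}$, there is a CaTherine wheel $f_\rho$ with $Z^+=Z_\rho$ if and only if $\rho$ is regular. This wheel is unique. The root ∞ is regular and has a single preimage under $f_\infty$.

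Let $g:\mathbb R\to\mathbb C$ be $f_\infty$ with that preimage removed. We parametrize it by area if γ<2, and arbitrarily if γ=2. With $\Gamma$ the geodesic ray from 0, put
$$b(z)=\lim_{t\to\infty}\big(D(z,\Gamma(t))-t\big),\qquad H=b\circ g,\qquad d_H(s,t)=H(s)+H(t)-2\min_{[s\wedge t,\,s\vee t]}H .$$

**Theorem B (gluing).** Let $\gamma\in(0,2]$. Almost surely, for all $\rho\in\hat{\mathbb C}$ and $z,w\in\mathbb C$, the distance $D(z,w)$ is the infimum of the lengths of finite concatenations of ρ-segments from $z$ to $w$. Moreover,
$$D(z,w)=\inf\Big\{\sum_{i=1}^k d_H(s_i,t_i):\ g(s_1)=z,\ g(t_i)=g(s_{i+1}),\ g(t_k)=w\Big\}.\tag{1}$$

**Theorem C (regularity).** Almost surely, the following hold for every compact $K\subset\mathbb C$ and every $\delta>0$.

1. Let γ≤2. For all small $r$, all regular $\rho$ and all $J$, if $f_\rho(J)\subset K$ has Euclidean diameter $r$, then it contains a Euclidean disc of radius $r^{1+\delta}$.
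2. If γ<2, the same holds for $D$-diameters and $D$-balls.
3. Let γ<2, and let $d_\gamma$ be the Hausdorff dimension of $(\mathbb C,D)$. For all sufficiently short intervals with $g[s,t]\subset K$,
$$(t-s)^{1/d_\gamma+\delta}\le\operatorname{diam}_D g[s,t]\le(t-s)^{1/d_\gamma-\delta}.$$
Also, Hausdorff dimensions satisfy $\dim_D g(E)=d_\gamma\dim E$ for every $E\subset\mathbb R$.

These theorems rest on the following one. An *ℓ-room* is an open set $U$ with a set $F\subset\mathbb C\setminus U$ of at most two points, its *gates*, such that every geodesic of length ℓ starting in $U$ meets $F$. Let $W_\ell=W_\ell(h)$ be the union of all ℓ-rooms. It is open and increases with ℓ.

**Theorem D (pattern theorem).** Let $\gamma\in(0,2]$. Almost surely, every nonconstant geodesic meets $W_\ell$ for every $\ell>0$.

Along the way we obtain strong confluence at γ=2 (Proposition 6) and the quantitative statement conjectured in [BK] (Corollary 11).

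To prove Theorem D, we penalize time spent in $W_\ell$ and modify the field locally, in the spirit of [vdBK, GM3, DG3]. We carry out the comparison under an exponential tilt. This gives a bound strong enough to treat all geodesics together. Theorem A then follows from the topological criterion of [CG]. We use no result of [BK].

## 2. Cited inputs

Write $B_r(z)$ for the open Euclidean disc, $B_r=B_r(0)$, and $h_r(z)$ for the circle average. Let $Q=2/\gamma+\gamma/2\ge2$. Put
$$A_k(x)=\{8^{-k}<|z-x|<5\cdot8^{-k}\},\qquad S_k(x)=\partial B_{3\cdot 8^{-k}}(x).$$

**(I1) The metric** ([DDDF, DFGPS, GM3] for γ<2; [Pf, DG2, DG3] for γ=2). Almost surely $D$ is a proper geodesic metric inducing the Euclidean topology. Its internal metric on an open set is determined by the field there. For a constant $\xi=\xi(\gamma)>0$, adding a continuous function φ to $h$ multiplies the length element by $e^{\xi\varphi}$. The field $h^{z,r}=h(r\cdot+z)-h_r(z)$ has the law of $h$, and
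$$D_h(r\cdot+z,\,r\cdot+z)=r^{\xi Q}e^{\xi h_r(z)}D_{h^{z,r}}.$$

**(I2) Uniqueness** [MQ1; DDG, Lemma 4.2]. Two fixed points $x,y$ are almost surely joined by a unique geodesic $\Gamma_{x,y}$.

**(I3) Confluence** [GM1; DG1, Theorems 1.6 and 1.7]. Fix $x$. Let $\mathcal B_s^\bullet$ be the closed $D$-ball of radius $s$ about $x$, with its bounded complementary components filled in. Almost surely, for each $s>0$, all geodesics from $x$ to points outside $\mathcal B^\bullet_s$ share an initial segment. Also, for all $t<s$, the leftmost geodesics from $x$ to points of $\partial\mathcal B_s^\bullet$ have only finitely many restrictions to $[0,t]$. A unique geodesic is leftmost.

**(I4) Iteration across annuli** [GM2, Lemma 3.1]. For each $q>0$ there are $p<1$ and $C$ with the following property. Suppose each event $E_k$ has probability at least $p$ and is determined by $h|_{A_k(x)}$ modulo constants. Then the probability that $m$ given consecutive events all fail is at most $C8^{-qm}$.

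**(I5) Subcritical estimates** [DFGPS; AFS, Theorem 1.1]. Let γ<2. Almost surely, $D(z,w)\le C|z-w|^{\alpha}$ locally, for a deterministic $\alpha>0$. Moreover, $D$-balls of radius $r$ have μ-mass $r^{d_\gamma+o(1)}$ as $r\to0$, uniformly over centres in compact sets.

**(I6) Existence of wheels** [CG, Theorem 1.3]. Suppose $Z\subset\hat{\mathbb C}$ is dense, any two of its points are joined by a unique arc in $Z$, and each of its points is interior to such an arc. Suppose also that $Z$ has *short hair*: for each $\delta>0$ there is a finite tree in $Z$ whose complementary path components in $Z$ have spherical diameter less than δ. Then $Z=Z^+$ for a unique wheel.

**(I7) Properties of wheels** [CL, §1; CG, §§2.3–2.4]. The trees $Z^\pm$ are disjoint and contain no Jordan curve. The set $f(J)\cap Z^+$ is path-connected and dense in $f(J)$. Each of the one or two open arcs forming $\partial f(J)\setminus f(\partial J)$ lies in $Z^+$ or in $Z^-$. A point outside $Z^+$ has a single preimage if all arcs in $Z^+$ tending to it eventually coincide.

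Fix a countable set $\mathcal X$ of smooth compactly supported functions $\mathbb C\to[0,1]$ such that, whenever $K\subset O$ with $K$ compact and $O$ open, some $\chi\in\mathcal X$ equals 1 on $K$ and is supported in $O$. Enumerate
$$\Phi=\{m\chi-m'\chi':\ m,m'\in\mathbb Z_{\ge0},\ \chi,\chi'\in\mathcal X\}.$$
By Cameron–Martin, (I2) and (I3) hold almost surely for all rational points and all the fields $h+\varphi$ with $\varphi\in\Phi$. All σ-algebras are completed.

We often use the following consequence of Arzelà–Ascoli. If σ is the only geodesic between its endpoints, then geodesics whose endpoints converge to those of σ converge uniformly to σ.

## 3. Building a room

Call a geodesic *typical* if it is a nonconstant segment of some $\Gamma_{x,y}$ with $x,y$ rational. The lemmas of this section hold almost surely.

**Lemma 1.** Let $x$ be rational, let $\sigma:[0,T]\to\mathbb C$ be the only geodesic from $x$ to a point $y$, and let $t<T$. Then $\Gamma_{x,y'}$ agrees with σ on $[0,t]$ for all rational $y'$ near $y$.

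*Proof.* Fix $s\in(t,T)$ and an arc β from $y$ to ∞ meeting σ only at $y$. The compact set $K=\beta\cap\{D(x,\cdot)\le s\}$ is disjoint from σ. Take $\chi\in\mathcal X$ equal to 1 near $K$ and to 0 near σ. For large $m$, the metric $D'=D_{h+m\chi}$ satisfies $D'(x,\cdot)>s$ on β. So $y$ lies outside the filled $D'$-ball of radius $s$ about $x$.

As $y'\to y$ we have $\Gamma_{x,y'}\to\sigma$. Thus $\Gamma_{x,y'}$ eventually avoids $\operatorname{supp}\chi$, and is the unique $D'$-geodesic between its endpoints. At time $s$ it is on the boundary of the filled $D'$-ball. By (I3), its restriction to $[0,t]$ has finitely many possible values. These restrictions converge to $\sigma|_{[0,t]}$, so they eventually equal it. ∎

The next proof uses the crossing argument of [AKM]; see also [MQ2].

**Lemma 2.** If $\sigma:[0,T]\to\mathbb C$ is typical, then every geodesic with endpoints close enough to those of σ passes through $\sigma(T/2)$.

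*Proof.* Let $\sigma\subset\Gamma_{x,y}$, with the same orientation. By the Schoenflies theorem, choose topological coordinates in which σ is a horizontal segment. Take small disjoint boxes centred at $u=\sigma(T/4)$ and $v=\sigma(3T/4)$. Choose $\eta<T/4$ such that the closed $D$-balls of radius $3\eta$ about $u$ and $v$ lie inside the boxes. Put $u'=\sigma(T/4+\eta)$ and $v'=\sigma(3T/4-\eta)$.

By Lemma 1 there are rational points $v_\pm$ within η of $v$, strictly above and below σ, such that $\Gamma_{x,v_\pm}$ follows $\Gamma_{x,y}$ up to $v'$. The geodesics from $v_\pm$ to $u$ are then unique. Applying Lemma 1 to them gives rational points $u_\pm$ within η of $u$, strictly above and below σ, such that all four geodesics $\Gamma_{u_\pm,v_\pm}$ follow σ from $u'$ to $v'$.

Let $K_u$ be the union of the geodesics from $u_\pm$ to $u'$, and define $K_v$ likewise. Each set lies in its box and joins a point above σ to a point below it. Hence any path uniformly close to σ meets both sets. The geodesic from a point of $K_u$ to a point of $K_v$ is unique, being part of one of the four geodesics above, and it contains $\sigma(T/2)$. ∎

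Let $d_h$ be the internal metric of $D_h$ on $B_3$. Say that $\varphi\in\Phi$ *builds* the open set $U\subset B_2$ if:

- $\operatorname{supp}\varphi\subset B_2$ and $\overline{\{\varphi<0\}}\subset U$;
- some set of at most two points outside $U$ meets every $d_{h+\varphi}$-geodesic from $U$ to $\partial B_2$.

**Lemma 3.** For all $x,y\in\partial B_2$ and $\delta>0$, some $\varphi\in\Phi$ builds a set $U$ and satisfies $d_{h+\varphi}(x,y)<\delta$.

*Proof.* If $x=y$, take $\varphi=0$ and $U=\emptyset$. Otherwise we make a cheap region and surround it by a wall with two openings.

*An arc from $x$ to $y$.* Join by geodesics a sequence of rational points of $B_2$ converging rapidly to $x$. Do the same at $y$. This gives disjoint paths in $B_3$, each of length less than $\delta/3$, from $x$ and $y$ into some $B_r$ with $r<2$. Extract simple arcs $\beta_1,\beta_2$ starting at $x,y$ and meeting $\overline B_r$ only at their tips. Together with the chord joining the tips, they form a simple arc α.

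Near its tip, $\beta_i$ is covered by finitely many typical geodesics. By Baire's theorem it has a typical subarc $\sigma_i$ arbitrarily near the tip and not containing it. Choose these so that the subarc of α spanning $\sigma_1\cup\sigma_2$ lies in $B_2$. The Schoenflies theorem, followed by a vertical compression of the coordinates, gives a homeomorphism Ψ of $\mathbb C$ with
$$\alpha\subset\Psi(\mathbb R),\qquad\sigma_1=\Psi[-2,-1],\qquad\sigma_2=\Psi[1,2],\qquad\Psi(\overline B_2)\subset B_2 .$$
Put $I=\Psi(B_1)$ and $A=\Psi(\{1<|z|<2\})$. The chord lies in $I$, and $\alpha\cap\overline A=\sigma_1\cup\sigma_2$.

*The cheap region.* Choose $\psi=m\chi$, supported in $I$, so that the tips are joined in $I$ by a path of $(h-\psi)$-length less than $\delta/3$. Choose $U$ open with $\operatorname{supp}\psi\subset U$ and $\overline U\subset I$.

*The wall.* Apply Lemma 2 to the middle third of $\sigma_i$. It gives closed discs $N_i,N_i'$ about the endpoints of that third such that all $D$-geodesics between them contain the midpoint $p_i$. Let $G_i$ be the union of these geodesics. After shrinking the discs, $G_i$ is a compact subset of $A$, and $\sigma_1\cup G_1$ is disjoint from $\sigma_2\cup G_2$. Let
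$$\Omega=A\setminus(\sigma_1\cup G_1\cup\sigma_2\cup G_2).$$
Take $\chi_n\in\mathcal X$, supported in Ω and equal to 1 on the $n$th set of a compact exhaustion of Ω. Put $\varphi_n=n\chi_n-\psi$. The arcs $\beta_i$ avoid Ω, so $d_{h+\varphi_n}(x,y)<\delta$.

We claim that $\varphi_n$ builds $U$ for large $n$. If not, then for infinitely many $n$ there is a $d_{h+\varphi_n}$-geodesic $P_n\subset\overline B_2$ from $U$ to $\partial B_2$ avoiding $p_1$ and $p_2$. Pass to a subsequence along which the endpoints converge to $z$ and $w$. Neither point lies in $\overline\Omega$.

Let $L$ be the infimum of the $(h-\psi)$-lengths of paths from $z$ to $w$ in $B_3\setminus\Omega$. It is finite, since one can cross $A$ along $\beta_1$. We have $\limsup\operatorname{len}_{h+\varphi_n}(P_n)\le L$. So a further subsequence converges uniformly to a path $P$ of $(h-\psi)$-length at most $L$. This path avoids Ω, for otherwise $\operatorname{len}_{h+\varphi_n}(P_n)\to\infty$. Hence $P$ is a shortest path in $B_3\setminus\Omega$.

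A crossing of $A$ by $P$ lies in one of the sets $\sigma_i\cup G_i$, so it joins the endpoints of $\sigma_i$. It is no longer than $\sigma_i$, so it equals $\sigma_i$. Therefore, for large $n$, the path $P_n$ has a subpath in $A$ from $N_i$ to $N_i'$.

Compare this subpath with a $D$-geodesic having the same endpoints. The latter lies in $G_i$, where $\varphi_n=0$, while $\varphi_n\ge0$ on $A$. So the subpath is itself a $D$-geodesic. It therefore contains $p_i$, a contradiction. ∎

## 4. Proof of Theorem D

### 4.1. Active discs

Put $c_h=d_h(\partial B_1,\partial B_2)$. Let $E_N$ be the event that the following two conditions hold.

- We have $c_h\ge4/N$, and $\overline B_2$ has $d_h$-diameter at most $N$.
- For all $x,y\in\partial B_2$, one of the first $N$ functions $\varphi\in\Phi$ builds a set $U$ and satisfies
$$d_{h+\varphi}(x,y)<c_h/2,\qquad d_{h+\varphi}(\{\varphi<0\},B_3\setminus U)\ge1/N,$$
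$$\operatorname{diam}_{d_{h+\varphi}}\overline B_2\le N,\qquad|(h,\varphi)_\nabla|+(\varphi,\varphi)_\nabla\le N .$$

This event is determined by $h|_{B_3}$. Lemma 3 and compactness of $\partial B_2\times\partial B_2$ give $\mathbb P(E_N)\to1$.

Let $\beta=\min(\xi,1/8)$. For a large integer $n$, set
$$\varepsilon=8^{-n},\quad a=\varepsilon^{20\xi Q+\beta},\quad R=\varepsilon^{-2\beta},\quad\ell=2NRa,\quad\kappa=\frac a{7N\ell}.$$
Then $\kappa<1$, and $\ell\to0$ as $n\to\infty$.

Let $\mathcal F$ be the family of discs $B=B_{2r}(z)$ with $r=8^{-k-1}$, $2n\le k\le100n$ and $z\in r\mathbb Z^2\cap B_{0.9}$. Each point lies in $O(n)$ of them. The *core* of $B$ is $B_r(z)$, and its *level* is $a_B=r^{\xi Q}e^{\xi h_r(z)}$. Call $B$ *active* if $h^{z,r}\in E_N$ and $a\le a_B\le Ra$.

A site $s\in\varepsilon\mathbb Z^2\cap B_{0.8}$ is *bad* if some path from $B_\varepsilon(s)$ to $\partial B_{3\varepsilon}(s)$ avoids the cores of all active discs contained in $B_{4\varepsilon}(s)$. Let $Y$ be the number of bad sites.

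**Lemma 4.** For a suitable fixed $N$, we have $\mathbb P(Y=0)\to1$ as $n\to\infty$.

*Proof.* Put $r=8^{-k-1}$. Let $E_k(x)$ be the event that every $z\in r\mathbb Z^2$ with $B_r(z)\cap S_k(x)\ne\emptyset$ satisfies
$$h^{z,r}\in E_N\quad\text{and}\quad|h_r(z)-h_{3\cdot8^{-k}}(x)|\le N.$$
This event is determined by $h|_{A_k(x)}$ modulo constants. It involves boundedly many $z$, so its probability tends to 1 as $N\to\infty$, uniformly in $k$ and $x$.

Let $\Lambda=8^{-100n}\mathbb Z^2\cap B_{0.9}$, a set of $O(8^{200n})$ points. For $x\in\Lambda$ put $M_k(x)=h_{3\cdot8^{-k}}(x)/\log8$. This is a centred Gaussian variable of variance at most $k/\log8$, and $M_k-M_j$ has variance $|k-j|/\log8$.

Choose $\theta,\zeta\in(0,1)$ with $\xi(\theta+2Q\zeta)<\beta$ and $\theta^2/(4\zeta)>201$. Then choose $N$ so that (I4) applies with $q=201/\zeta$. With probability tending to 1, the following hold, where all indices lie in $[2n,100n]$.

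1. For each $x\in\Lambda$, every block of $\lceil\zeta n\rceil$ consecutive indices contains a $k$ for which $E_k(x)$ occurs.
2. For each $x\in\Lambda$, we have $|M_k(x)-M_j(x)|\le\theta n$ whenever $|k-j|\le2\zeta n$.
3. For each $x\in\Lambda$, we have $M_{2n}(x)\ge-30n$.
4. At most $8^{90n}$ points of Λ have $M_{100n}(x)>150n$.

The first three follow from union bounds. The fourth follows from Markov's inequality, since the expected number of such points is $O(8^{87.5n})$.

Take a path from $B_\varepsilon(s)$, stopped on $\partial B_{3\varepsilon}(s)$. It comes within $8^{-100n}$ of at least a constant times $8^{99n}$ points of Λ. One of these points, $x$, has $M_{100n}(x)\le150n$. Put $m_k=M_k(x)-Qk$. As $Q\ge2$,
$$m_{2n}\ge-17Qn,\qquad m_{100n}\le-25Qn .$$
Choose $j$ with $m_{j-1}>-20Qn\ge m_j$. In a block containing $j$, choose $k$ such that $E_k(x)$ occurs. Then $|m_k+20Qn|\le(\theta+2Q\zeta)n$.

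The path meets $S_k(x)$, so it meets the core of a disc $B\subset B_{4\varepsilon}(s)$ considered in $E_k(x)$. The level of this disc is $8^{\xi m_k+O(1)}$, which lies in $[a,Ra]$ for large $n$. So $B$ is active. ∎

### 4.2. A penalized metric

Write $W=W_\ell$. The *cost* of a path is its length plus κ times the length it spends in $W$. Let $\tilde D$ be the minimal cost, so that $D\le\tilde D\le2D$. Optimal paths exist, because $D$ is proper and the cost is lower semicontinuous.

Fix $\delta\in(0,0.1)$ and deterministic points $u,v\in B_{0.6}$ with $|u-v|\ge\delta$. Constants below do not depend on $n,u,v$. Put
$$X=\frac{\tilde D(u,v)-D(u,v)}{\ell},\qquad\Theta=X+Y .$$

Let $\mathrm{Piv}_B$ be the event that every optimal path from $u$ to $v$ spends length at least $a/N$ in $W\cap B$. An optimal path spends length at most $\ell X/\kappa$ in $W$. Since the discs have overlap $O(n)$,
$$\sum_{B\in\mathcal F}\mathbf 1_{\mathrm{Piv}_B}\le Cn\frac{\ell X}{a\kappa}\le C'nR^2X.\tag{2}$$

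For $B\in\mathcal F$ with $u,v\notin\overline B$, let $\mathrm{Hit}_B$ be the event that $B$ is active and some optimal path meets its core. Before leaving $B_\delta(u)$, an optimal path crosses from $B_\varepsilon(s)$ to $\partial B_{3\varepsilon}(s)$ for at least $c/\varepsilon$ sites whose discs $\overline B_{4\varepsilon}(s)$ are disjoint and avoid $u,v$. Therefore
$$\sum_B\mathbf 1_{\mathrm{Hit}_B}\ge c/\varepsilon-Y.\tag{3}$$

**Lemma 5.** $\mathbb E[e^{-\Theta};\mathrm{Hit}_B]\le C\,\mathbb E[e^{-\Theta};\mathrm{Piv}_B]$.

*Proof.* On $\mathrm{Hit}_B$, let $P$ be an optimal path meeting the core. Let $x,y$ be its first and last points in $\overline B$. Take the φ and $U$ that $E_N$ provides for $x,y$, rescaled to $B$. Primes refer to the field $h'=h+\varphi$.

The set $\overline B$ has diameter at most $Na_B\le\ell/2$ for both $D$ and $D'$. So a $D'$-geodesic of length ℓ from $U$ reaches $\partial B$, and up to that time it is a geodesic of the internal metric. Hence $U\subset W'$.

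*Step 1: Θ changes by $O(1)$.* Let
$$\mathcal N=\{D(\cdot,\overline B)\le\ell\}=\{D'(\cdot,\overline B)\le\ell\}.$$
This set has diameter at most $3\ell$ in both metrics. The two metrics have the same geodesics of length ℓ starting outside $\mathcal N$. So $W$ and $W'$ agree outside $\mathcal N$, and so do the costs.

For either field, the part of a path between its first and last visits to $\mathcal N$ can be replaced by a path of cost at most $6\ell$. It follows that $|\tilde D'(u,v)-\tilde D(u,v)|\le6\ell$, and that optimal paths spend length at most $6\ell$ in $\mathcal N$. Similarly $|D'(u,v)-D(u,v)|\le\ell$. Thus $|X'-X|\le7$. Only boundedly many sites are affected by φ, so $|Y'-Y|\le C$.

*Step 2: $h'\in\mathrm{Piv}_B$.* Write $B=B_{2r}(z)$ and $L=a_B\,c_{h^{z,r}}$, so that $4a/N\le L\le\ell$. The part of $P$ from $x$ to $y$ has length at least $L$. Replace it by a path of $h'$-length less than $L/2$. The new path spends length at most $7\ell$ in $\mathcal N$, so
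$$\tilde D'(u,v)\le\tilde D(u,v)-2a/N+7\kappa\ell .$$

If some $h'$-optimal path avoided $\{\varphi<0\}$, computing its cost for $h$ would give $\tilde D(u,v)\le\tilde D'(u,v)+6\kappa\ell$. This is impossible because $13\kappa\ell<2a/N$. So every $h'$-optimal path meets $\{\varphi<0\}$. It then spends $h'$-length at least $a_B/N\ge a/N$ in $U\subset W'\cap B$.

*Step 3: change of measure.* There are at most $N$ deterministic possibilities for φ. Each is supported in $B_1$, so it preserves the normalization of $h$. Put $G=e^{-\Theta}\mathbf 1_{\mathrm{Piv}_B}$. Steps 1 and 2, and the bound on Dirichlet products in $E_N$, give
$$e^{-\Theta(h)}\mathbf 1_{\mathrm{Hit}_B}(h)\le C\sum_\varphi G(h+\varphi)\,e^{-(h,\varphi)_\nabla-\frac12(\varphi,\varphi)_\nabla}.$$
By Cameron–Martin, each summand has expectation $\mathbb E\,G(h)$. ∎

### 4.3. Conclusion

Sum Lemma 5 over $B$, and use (2) and (3). Since $R^2\le\varepsilon^{-1/2}$, for large $n$ we get
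$$\mathbb E\,e^{-\Theta}\le C\varepsilon nR^2\,\mathbb E[\Theta e^{-\Theta}]\le\varepsilon^{1/3}\,\mathbb E[\Theta e^{-\Theta}].$$
Split the last expectation at $\Theta=t_0:=\varepsilon^{-1/3}/2$. Since $te^{-t}$ decreases for $t\ge1$, the right side is at most $\frac12\mathbb E\,e^{-\Theta}+\frac12e^{-t_0}$. Hence
$$\mathbb E\,e^{-\Theta}\le\exp(-\varepsilon^{-1/3}/2).$$

The family $\mathcal F$ has $\varepsilon^{-O(1)}$ members. So, with probability tending to 1, we have $Y=0$, and $X>3$ for all pairs of centres $u,v\in B_{0.6}$ with $|u-v|\ge\delta$.

On this event, suppose that a geodesic $P\subset B_{1/2}$ avoids $W$ and has endpoints at Euclidean distance at least $2\delta$. Since $Y=0$, it meets an active disc near each endpoint, at times $s$ and $t$. The centres $u,v$ of these discs satisfy $|u-v|\ge\delta$, and lie within $D$-distance $\ell/2$ of $P(s)$ and $P(t)$. Thus
$$\tilde D(u,v)\le|t-s|+2\ell,\qquad D(u,v)\ge|t-s|-\ell .$$
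So $X\le3$, a contradiction.

For fixed $\ell_0>0$ we have $W_\ell\subset W_{\ell_0}$ when $n$ is large. So almost surely every such geodesic meets $W_{\ell_0}$. Taking countably many values of δ and $\ell_0$, and rational translates of $B_{1/2}$, proves Theorem D. ∎

## 5. Strong confluence and Theorem A

Since geodesics are simple, rooms have the following property.

> (∗) If a geodesic visits an ℓ-room at a time at least ℓ from both of its ends, then it visits one gate in the preceding time ℓ and the other gate in the following time ℓ.

For γ<2, parts (a) and (b) of the next proposition are due to [BK], and part (d) to [GPS].

**Proposition 6.** Let $\gamma\in(0,2]$. Almost surely the following hold, where $P:[0,T]\to\mathbb C$ is any geodesic and $0<s<t<T$.

- (a) $P[s,t]$ is the only geodesic between its endpoints.
- (b) If geodesics $P_n$ converge uniformly to $P$, then $P[s,t]\subset P_n$ for large $n$.
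- (c) For each compact $K$ and $\delta>0$, some finite set meets every geodesic of length δ starting in $K$.
- (d) For each $r$ there are $r'>r$ and a point outside $\overline B_r$ that lies on every geodesic from $\overline B_r$ to $\partial B_{r'}$.

*Proof.* For small ℓ, Theorem D gives ℓ-rooms $U_1,U_2$ that $P$ visits at times in $(2\ell,s-\ell)$ and $(t+\ell,T-2\ell)$. By (∗), their gates are interior points of $P$, lying before time $s$ and after time $t$ respectively.

(a) Take rational points $x\in U_1$ and $y\in U_2$ with $D(x,y)>\ell$. The unique geodesic $\Gamma_{x,y}$ contains a gate of each room. It therefore agrees with $P$ between these gates, and its segments are unique geodesics.

(b) For large $n$, property (∗) shows that $P_n$ contains all four gates. Now apply (a).

(c) These geodesics form a compact family. By (b), each member has a neighbourhood whose members all contain its midpoint.

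(d) By (I3), some point $p\neq0$ is interior to all geodesics from 0 to $\partial B_1$. By (b) and compactness, $p$ lies on all geodesics from $\overline B_\eta$ to $\partial B_1$ when η is small. By scaling, for fixed $r$ the stated property holds with probability tending to 1 as $r'\to\infty$. It suffices to take $r\in\mathbb N$. ∎

Geodesic rays exist from every point, by properness. By (a) and (d), any two rays eventually coincide. They also coincide after any common point that is interior to one of them. With (I3), this shows that ∞ is regular.

**Proof of Theorem A.** Suppose first that ρ is not regular, so that $\rho\in\mathbb C$. Two distinct ρ-geodesics from a rational point share an initial segment, by (I3). By (a), once they separate they do not meet again before ρ. Hence $\rho\in Z_\rho$, and $Z_\rho$ contains a Jordan curve. By (I7) there is no wheel.

Now let ρ be regular, and write $Z=Z_\rho$. This set is dense, and each of its points is interior to an arc in $Z$. We check the remaining hypotheses of (I6).

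*Each $z\in Z$ has a unique ρ-geodesic $P_z$.* We have shown this for $\rho=\infty$. Let ρ be finite, and let $z$ be interior to a ρ-geodesic $P$. Take an ℓ-room whose gates lie on $P$ before $z$, and a rational point $x$ in it with $D(x,\rho)>\ell$. The ρ-geodesic from $x$ reaches a gate. It may be continued from there along $P$ to $z$, and then along any ρ-geodesic from $z$, without changing its length. Regularity now gives the claim.

It follows that $P_z$ and $P_w$ coincide after their first meeting, which takes place in $Z$. This defines an arc $[z,w]\subset Z$ made of at most two ρ-segments.

*Arcs are unique.* As in [CG], for $y\in Z\setminus\{\rho\}$ let $\Delta_y$ be the closed set of points having a ρ-geodesic through $y$. Let $z\in\Delta_y\cap Z$ with $z\ne y$. If $z_n\to z$, then ρ-geodesics from $z_n$ converge locally uniformly to $P_z$. By (b) they eventually contain $y$. Thus
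$$(\Delta_y\cap Z)\setminus\{y\}\ \text{ is open and closed in }Z\setminus\{y\}.\tag{4}$$
If $y$ is an interior point of $[z,w]$ other than the meeting point, then exactly one of $z,w$ lies in $\Delta_y$. So every path in $Z$ from $z$ to $w$ contains $[z,w]$.

*Short hair.* Fix $\delta>0$. Choose a closed disc $K\subset\mathbb C$ whose complement has spherical diameter less than δ. Every geodesic of spherical diameter at least δ has a segment of some fixed length starting in $K$. By (c), a finite set $F$ meets all such geodesics.

Remove from $Z$ the finite tree spanned by $F\cap Z$. Two points in the same path component of the remainder are joined by at most two geodesics avoiding $F$. Their spherical distance is therefore less than $2\delta$. So (I6) gives the unique wheel $f_\rho$.

*The preimage of ∞.* Let $\rho=\infty$. Each $\Delta_y$ is bounded, since a ray that starts outside $B_{r'}$ and enters $B_r$ would visit the point in (d) twice. By (4), an arc in $Z$ from $z$ tending to ∞ contains every point of $P_z$, so it equals $P_z$. All such arcs eventually coincide, and (I7) applies. ∎

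## 6. Good annuli

A *λ-chamber* consists of:

- a $(\lambda/10)$-room $U$ of $D$-diameter less than $\lambda/10$, whose two gates are joined by a unique geodesic σ;
- a closed topological disc $O\subset U$, identified with $[-1,1]^2$ so that $\sigma\cap O=[-1,1]\times\{0\}$, whose centre we call $m$;
- an open neighbourhood $V\subset\operatorname{int}O$ of $m$ such that every geodesic of length $\lambda/10$ from $V$ hits σ before leaving $\operatorname{int}O$.

Let $V^\pm$ be the parts of $V$ in the open upper and lower halves of $O$.

**Lemma 7.** Every geodesic $P$ of length λ has a λ-chamber with $\sigma\subset P$ and $m=P(t)$ for some $t\in(0.4\lambda,0.6\lambda)$.

*Proof.* Theorem D, property (∗) and Proposition 6(a) give $U$ and σ. The Schoenflies theorem gives $O$.

If no $V$ works, there are geodesics of length $\lambda/10$ from points $z_n\to m$ that leave $\operatorname{int}O$ before hitting σ. Stop them at a gate. Along a subsequence, they converge to the part of σ from $m$ to that gate. By Proposition 6(b), they hit σ at times tending to 0. This is a contradiction. ∎

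For $A=A_k(x)$, put $S=S_k(x)$ and $\lambda=D(S,\partial A)/10$. The *hole* of $A$ is $B_{8^{-k}}(x)$, and its *outer disc* is $\overline B_{5\cdot8^{-k}}(x)$. From now on $N$ denotes a new constant. Call $A$ *good* if there is a list of at most $N$ λ-chambers such that:

- every geodesic of length λ starting on $S$ contains the σ of one of them;
- in each of them, $U$ contains the $D$-ball of radius $\lambda/N$ about $m$;
- in each of them, both $V^+$ and $V^-$ contain a $D$-ball of radius $\lambda/N$ and a Euclidean disc of radius $8^{-k}/N$.

We discard unused chambers, so that all listed chambers lie within $D$-distance $2\lambda$ of $S$.

**Lemma 8.** Let $\zeta\in(0,1)$ and write $n'=\lceil(1+\zeta)n\rceil$. There is an $N$ such that almost surely, for each compact $K$ and all large $n$, every $x\in8^{-n'}\mathbb Z^2\cap K$ has a good annulus $A_k(x)$ with $n\le k\le n'$.

*Proof.* The geodesics of length λ starting on $S$ form a compact family. Each has a chamber by Lemma 7, and by (∗) all nearby members contain the same σ. So the probability that $A$ is good tends to 1 as $N\to\infty$. By scaling, this probability does not depend on $k$ or $x$.

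All distances in the definition are computed inside $A$, and the definition is unchanged when $D$ is multiplied by a constant. So goodness is determined by $h|_A$ modulo constants. Apply (I4) with $q=6/\zeta$, a union bound and Borel–Cantelli. ∎

In particular, for large $n$, every point of a given compact set lies in the hole of a good annulus with $n\le k\le n'$.

## 7. Proof of Theorem B

Take $N$ from Lemma 8 with $\zeta=1/2$. Fix any ρ. Let $D^*(z,w)$ be the infimum of the lengths of finite concatenations of ρ-segments from $z$ to $w$. Then $D^*\ge D$, and $D^*$ satisfies the triangle inequality.

*Step 1: two covering observations.* For a point $p$ and $\delta>0$, let $K(p,\delta)$ be the set of points having a ρ-geodesic that visits $p$ within time δ. It is closed and has $D^*$-diameter at most $2\delta$.

Let $z\ne\rho$ and let δ be small. By Proposition 6(c), finitely many sets $K(p,\delta)$ cover a neighbourhood of $z$. Those containing $z$ still cover a neighbourhood of $z$. Hence $D^*(z,w)\to0$ as $w\to z$.

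Next, take a good annulus whose outer disc avoids ρ. Its circle $S$ is covered by at most $N$ sets $K(m,\lambda)$. Since $S$ is connected,
$$\operatorname{diam}_DS\le\operatorname{diam}_{D^*}S\le2N\lambda.\tag{5}$$
Taking $\rho=\infty$ shows that $\operatorname{diam}_DS\le 2N\lambda$ for every good annulus.

*Step 2: $D^*\le ND$.* We chain circles, as in [GM2]. Let $P:[0,T]\to\mathbb C$ be a nonconstant geodesic. If it contains ρ, it is a union of two ρ-segments and there is nothing to prove. So assume that it avoids ρ, and take $n$ large.

Set $t_0=0$. Given $t_j$, choose a good annulus from Lemma 8 with $P(t_j)$ in its hole. Call its circle $S^j$ and its parameter $\lambda_j$. Let $t_{j+1}$ be the next time $P$ hits $S^j$, and stop if there is none. We have $10\lambda_j\le t_{j+1}-t_j$, except at the last step, where $10\lambda_j\le T$. So $\sum\lambda_j\le T/5$.

The open discs bounded by the $S^j$ cover $P$. Keep only the maximal ones. Their union is connected, and any two that meet have intersecting boundaries. So their circles have connected union. By (5), this union has $D^*$-diameter at most $NT$. It comes within Euclidean distance $6\cdot8^{-n}$ of both ends of $P$. Letting $n\to\infty$ and using Step 1 gives $D^*(P(0),P(T))\le NT$.

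*Step 3: $D^*=D$.* Let $\mathcal O$ be the union of the open time intervals on whose closures $P$ is a ρ-segment. Fix $t\in(0,T)$, and take a small good annulus with $P(t)$ in its hole.

The geodesic meets $S$ both before and after time $t$. By (5), it does so within time $2N\lambda$ of $t$. So it traverses the σ of a listed chamber within time $(2N+1)\lambda$ of $t$. A ρ-geodesic from the centre $m$ passes through a gate, and by uniqueness it follows σ up to that gate. Both gates are at distance at least $\lambda/N$ from $m$.

Thus $\mathcal O$ contains an interval of length $\lambda/N$ within $(2N+1)\lambda$ of $t$, for arbitrarily small λ. So $(0,T)\setminus\mathcal O$ has no Lebesgue density point, and is therefore null.

The function $t\mapsto D^*(P(0),P(t))$ is Lipschitz by Step 2, and it is locally 1-Lipschitz on $\mathcal O$. Its derivative is therefore at most 1 almost everywhere. Hence $D^*(P(0),P(T))\le T$.

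*Step 4: formula (1).* Let $\rho=\infty$ and $Z=Z_\infty$. The function $b$ is 1-Lipschitz. It decreases at unit speed along every ray, because all rays merge.

If $z,w\in g[s,t]\cap Z$, then $[z,w]\subset g[s,t]$ by (I7). Hence
$$D(z,w)\le b(z)+b(w)-2\min_{[s,t]}H.$$
By density, $D(g(s),g(t))\le d_H(s,t)$. So $D$ is at most the infimum in (1).

For the converse, it suffices to realize the length of each ∞-segment, from $z$ down to $y$, as $d_H(s,t)$ with $g(s)=z$ and $g(t)=y$.

Suppose first that $z\in Z$. Choose preimages $s,t$ with no preimage of $y$ strictly between them, say with $s<t$. For $s<t'<t$, the set $g[s,t']\cap Z$ is connected, contains $z$ and avoids $y$. By (4) it lies in $\Delta_y$, where $b\ge b(y)$. By density, $\min_{[s,t]}H=b(y)$. So $d_H(s,t)=b(z)-b(y)=D(z,y)$.

If $z\notin Z$, approximate it along the segment. The map $g$ is proper, so the corresponding times converge along a subsequence, and $d_H$ is continuous. ∎

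## 8. Proof of Theorem C

**Lemma 9.** Let ρ be regular and $f=f_\rho$. Let $P\subset f(J)\cap Z_\rho$ be a geodesic meeting the hole of a good annulus. Suppose that the outer disc avoids ρ, $f(\partial J)$ and the ends of $P$. Then $f(J)$ contains $V^+$ or $V^-$ for a listed chamber.

*Proof.* Write $Z=Z_\rho$. The geodesic $P$ contains the σ of a listed chamber. The room $U$ of this chamber is at $D$-distance at least $8\lambda$ from $\{\rho\}\cup f(\partial J)$.

We first show that
$$\partial f(J)\cap Z\cap U\subset\sigma.\tag{6}$$
By (I7), a point $z$ of this set lies on an open arc in $Z$ whose ends tend to $f(\partial J)$. So $z\in[z_1,z_2]$ for some $z_1,z_2\in Z$ at distance more than λ from $z$. Thus $z$ lies on $P_{z_1}$ or $P_{z_2}$, at distance more than λ from both ends. By (∗), it lies on σ.

Let $E$ be the union of $f(\partial J)$ with those arcs of $\partial f(J)\setminus f(\partial J)$ that lie in $Z^-$. This set is compact and disjoint from σ. So, in the coordinates of $O$, the strips $(-1,1)\times(0,\eta)$ and $(-1,1)\times(-\eta,0)$ avoid $E$ for small η. By (6), they avoid $\partial f(J)$.

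The point $m$ belongs to the disc $f(J)$, which is the closure of its interior. So one of the strips meets $f(J)$, and is therefore contained in it. Say it is the upper strip.

Let $z\in V^+\cap Z$. Before hitting σ, the geodesic $P_z$ stays in $Z$ and in the upper half of $O$, and it enters the upper strip. By (6) it does not meet $\partial f(J)$ during this time. Hence $z\in f(J)$. Since $Z$ is dense and $f(J)$ is closed, $V^+\subset f(J)$. ∎

**Lemma 10.** Let γ<2 and $\delta\in(0,1)$. For a suitable $N$, almost surely the following holds for each compact $K$ and all small $T$. Let $P\subset K$ be a geodesic of length $T$, and let Σ be a set of at most five points that includes its ends. Then $P$ meets the hole of a good annulus whose outer disc avoids Σ and which has $\lambda\ge T^{1+\delta}$.

*Proof.* The geodesic spends time at least $T/2$ at $D$-distance at least $T/20$ from Σ. By (I5), its Euclidean distance to Σ at those times is at least $T^L$, for a deterministic $L\ge1$. That distance is also at most the Euclidean diameter of $P$, which tends to 0 uniformly with $T$.

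So there is a large $n$, with $8^{-n}\ge T^L/64$, such that $P$ spends time at least $cT/\log(1/T)$ in
$$\{w:\ 8^{1-n}\le\operatorname{dist}(w,\Sigma)\le8^{2-n}\}.$$

Apply Lemma 8 with $\zeta=\delta/(4L)$. The displayed set is covered by $O(8^{2\zeta n})=O(T^{-\delta/2})$ discs $B_{8^{-n'}}(x)$ that meet it, with $x\in8^{-n'}\mathbb Z^2$. In one of them, $P$ spends time at least $cT^{1+\delta/2}/\log(1/T)$.

The good annulus about this $x$ has its outer disc disjoint from Σ. So $P$ starts and ends outside its circle $S$. By (5), $P$ spends time at most $2N\lambda$ inside $S$. Thus $\lambda\ge T^{1+\delta}$ for small $T$. ∎

**Proof of Theorem C.** Suppose that $f_\rho(J)$ has diameter $r$ in either metric. By (I7), the set $f_\rho(J)\cap Z_\rho$ contains a ρ-segment $P$ of diameter at least $r/3$ in that metric. Let Σ consist of the ends of $P$, the points of $f_\rho(\partial J)$, and ρ if it is finite.

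*Part 1.* Some $w\in P$ is at Euclidean distance at least $r/100$ from Σ. Choose $n$ with $r/8000<8^{-n}\le r/1000$. Lemma 8, with $\zeta<\delta$, gives a good annulus with $w$ in its hole and with outer disc disjoint from Σ. By Lemma 9, $f_\rho(J)$ contains a disc of radius $8^{-n'}/N$. This is at least $r^{1+\delta}$ for small $r$.

*Part 2.* Apply Lemma 10 with a smaller δ, and then Lemma 9.

*Part 3.* Let $r=\operatorname{diam}_Dg[s,t]$. The set $g[s,t]$ lies in a $D$-ball of radius $2r$. By Part 2 it contains a $D$-ball of radius $r^{1+o(1)}$. So (I5) gives
$$t-s=\mu(g[s,t])=r^{d_\gamma+o(1)}$$
uniformly, which is the two-sided estimate. Its upper bound implies $\dim_Dg(E)\le d_\gamma\dim E$.

For the reverse inequality, we may assume that $E$ is bounded. Consider a $D$-ball of small radius $r$ that meets $g(E)$. Divide $\mathbb R$ into intervals of length $r^{d_\gamma+\delta}$. Those whose images meet the ball have images inside the concentric ball of radius $2r$. These images overlap in μ-null sets, because $\mu(g[s,t])=t-s$ for all $s<t$. By (I5), there are at most $r^{-2\delta}$ such intervals.

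Applying this to each ball in a cover of $g(E)$ gives
$$\dim E\le\frac{\dim_Dg(E)+2\delta}{d_\gamma+\delta}.$$
Now let $\delta\to0$. ∎

Finally, we prove the statement conjectured in [BK, Remark 3].

**Corollary 11.** Let γ<2. Almost surely, the following holds for each compact $K$, all $\alpha>0$ and $\delta\in(0,1)$, and all small ε. Let $P\subset K$ be a geodesic from $u$ to $v$ of length at least α. Let $P'$ be a geodesic within $D$-Hausdorff distance ε of $P$. Then $P$ and $P'$ coincide outside the $D$-balls of radius $\varepsilon^{1-\delta}$ about $u$ and $v$.

*Proof.* We have $\operatorname{len}P'\le\operatorname{len}P+2\varepsilon$, and $P'$ passes within ε of both $u$ and $v$. So the ends of $P'$ lie within $5\varepsilon$ of $u$ and $v$.

Apply Lemma 10 to the initial and final segments of $P$ of length $T=\varepsilon^{1-\delta}/4$, including $u$ and $v$ in Σ. Each segment contains the σ of a chamber with $\lambda/N\ge T^{1+\delta}/N>5\varepsilon$, whose room is at distance at least $8\lambda$ from $u$ and $v$.

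So $P'$ meets both rooms, and by (∗) it contains both segments σ. By Proposition 6(a), it agrees with $P$ between the centres of the two chambers. The rest of $P$ lies within $T$ of $\{u,v\}$. The rest of $P'$ has total length at most $2T+2\varepsilon$, so it lies within $3T+2\varepsilon<\varepsilon^{1-\delta}$ of $\{u,v\}$. ∎
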